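\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage{hyperref}
\numberwithin{equation}{section}
\setlist{noitemsep,topsep=4pt}

\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{assumption}[lemma]{Assumption}
\newtheorem{convention}[lemma]{Convention}
\newtheorem{remark}[lemma]{Remark}

\let\epsilon\varepsilon
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\bE}{\mathbf E}
\newcommand{\C}{\mathcal C}
\newcommand{\F}{\mathcal F}
\newcommand{\G}{\mathcal G}
\newcommand{\K}{\mathcal K}
\newcommand{\cH}{\mathcal H}
\newcommand{\cN}{\mathcal N}
\newcommand{\sH}{\mathsf H}
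\newcommand{\XX}{\mathbb X}
\newcommand{\sx}{\mathsf x}
\newcommand{\sy}{\mathsf y}
\newcommand{\sw}{\mathsf w}
\newcommand{\sm}{\mathsf m}
\newcommand{\sa}{\mathsf a}
\newcommand{\pp}{\mathsf p}
\newcommand{\qq}{\mathsf q}
\newcommand{\one}{\mathbf 1}
\newcommand{\wick}[1]{{:}#1{:}}

\begin{document}
\title{Homogenisation with feedback in nonlinear fractional environments}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove a homogenisation theorem for a slow variable coupled, in both directions, to a fast nonlinear equation driven by fractional Brownian motion of any Hurst parameter $H\ne\frac12$. The fast drift need only be dissipative at large distances. The effective equation is driven by Hermite processes and an independent Wiener process, and it has a drift created by the feedback. The role of the Hermite rank is taken by the order to which the fast equilibrium responds to a constant force. All ranks are covered, including the critical one. The key step is a decomposition of the noise which makes the fast motion conditionally Markov. It also gives exponential ergodicity without convexity.
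\end{abstract}

{\scriptsize\textit{keywords:} fractional noise, multi-scale, feedback, nonlinear response, Hermite processes, rough paths}

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

Fractional Brownian motion (fBM) is the standard model for noise with memory. If its Hurst parameter is $H\neq\frac12$, two unit increments a long time $t$ apart have correlation close to $H(2H-1)t^{2H-2}$. A system forced by such noise is not Markov. We ask how a slow variable moves when it interacts with a fast system of this kind.

For white noise the answer is classical \cite{PSV,PV}. The fast variable may solve a nonlinear equation which depends on the slow one, and the slow variable converges to a diffusion whose coefficients come from a Poisson equation. For fractional noise the theory is much less complete. Gehringer and Li \cite{GL} took the fast variable to be a fractional Ornstein--Uhlenbeck process. They found effective equations driven jointly by Wiener and Hermite processes, for Hermite ranks outside the interval $[\frac1{2(1-H)},\frac1{1-H}]$; see also \cite{GL2}. Gaussian Volterra processes are treated in \cite{GLS}. For Gaussian sequences, Elad Altman, Klose and Perkowski \cite{AKP} recently proved a rough invariance principle in the whole Breuer--Major range. In these works the environment is a Gaussian process given in advance, on which the slow variable does not act.

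For a nonlinear fractional environment with feedback, Li and Sieber \cite{LS} proved the averaging principle, that is, the law of large numbers. They assume that the fast drift is close to a contraction, and they also allow fractional noise in the slow equation. In \cite{HL1,HL2,LPSY} the fractional noise drives the slow equation, which is a different problem. To our knowledge, there has been no homogenisation theorem with feedback into a nonlinear fractional environment.

We prove such a theorem for the system
\begin{equation}\label{system}
\left\{\begin{aligned}
\dot x^\epsilon_t&=\sum_{k=1}^N\alpha(\epsilon,m_k)\,f_k(x^\epsilon_t,y^\epsilon_t), & x_0^\epsilon&=x_0\in\R^d,\\
dy^\epsilon_t&=\frac1\epsilon\, b(x^\epsilon_t,y^\epsilon_t)\,dt+\frac{\sigma}{\epsilon^{H}}\,dB_t, & y_0^\epsilon&=y_0\in\R^{d'}.
\end{aligned}\right.
\end{equation}
The drift $b(x,\cdot)$ is dissipative at large distances and is unrestricted on bounded sets. It may have several deep wells, limit cycles or a chaotic attractor.

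The fast equilibrium is not Gaussian, so the scales $\alpha$ cannot be read from a Hermite expansion. Instead we freeze $x$ and apply a constant force:
\begin{equation}\label{frozen}
dy_t=\big(b(x,y_t)+\sigma\theta\big)\,dt+\sigma\,dB_t,\qquad \theta\in\R^{d'}.
\end{equation}
Let $\pi^{x,\theta}$ be the one-time law of the stationary solution, see Theorem~\ref{thmB}. The \emph{response function} of an observable $f$ is
\[
\bar f(x,\theta)=\int f(x,y)\,\pi^{x,\theta}(dy).
\]
We say that $f$ has \emph{response rank at least $m$} if $D_\theta^r\bar f(x,0)=0$ for all $x$ and all $0\le r<m$. Set $m_*=\frac1{2(1-H)}$ and
\begin{equation}\label{alpha}
\alpha(\epsilon,m)=\begin{cases}
\epsilon^{m(H-1)},& m<m_*,\\
(\epsilon|\ln\epsilon|)^{-1/2},& m=m_*,\\
\epsilon^{-1/2},& m>m_*.
\end{cases}
\end{equation}

The effective equation is
\begin{equation}\label{limit}
dx_t=\sum_{0\le m<m_*}V_m(x_t)\,dZ^m_t+a(x_t)\,dt+\sqrt{\Sigma(x_t)}\,d\hat W_t .
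\end{equation}
Here $Z^m$ is the tensor-valued Hermite process of order $m$ built from $B$, with $Z^0_t=t$ and $Z^1=B$, and $\hat W$ is a Wiener process independent of $B$. The first integrals are Young integrals and the last is an It\^o integral. The vector fields are the static responses
\[
V_m(x)=\frac1{m!}\sum_{k:\,m_k=m}D^m_\theta\bar f_k(x,0).
\]
The other coefficients are given by a Green--Kubo formula in which the slow variable is switched at time $0$. Let $y^x$ be the stationary solution of \eqref{frozen} with $\theta=0$. Let $y^{x,x'}$ start from $y_0^x$ and solve $dy=b(x',y)dt+\sigma dB$ with the same noise. With $f=\sum_{k:\,m_k>m_*}f_k$, put
\begin{equation}\label{GK}
R(t,x,x')=\E\big[f(x,y^x_0)\otimes f(x',y^{x,x'}_t)\big],\qquad
A_\circ=\lim_{n\to\infty}\int_0^n\Big(1-\frac tn\Big)R(t,\cdot,\cdot)\,dt .
\end{equation}
If $m_*$ is an integer, put
\[
A_*^{ij}(x,x')=m_*!\,\big(H(2H-1)\big)^{m_*}\big\langle V^i_{m_*}(x),V^j_{m_*}(x')\big\rangle ,
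\]
and otherwise put $A_*=0$. Finally, with $A=A_\circ+A_*$,
\begin{equation}\label{coeff}
\Sigma(x)=A(x,x)+A(x,x)^\top,\qquad a^j(x)=(\partial A)^j(x):=\sum_{i=1}^d\partial_{x_i'}A^{ij}(x,x')\Big|_{x'=x}.
\end{equation}

\begin{maintheorem}\label{thmA}
Let $H\in(0,1)\setminus\{\frac12\}$ and let Assumption~\ref{ass} hold. Suppose that each $f_k$ has response rank at least $m_k\ge0$. Then the limit in \eqref{GK} exists, $A\in\C_b^\infty$, and \eqref{limit} has a unique solution $x$ starting from $x_0$. For every $T>0$ and $\gamma<\frac12$, the slow component $x^\epsilon$ of \eqref{system} converges weakly to $x$ in $\C^\gamma([0,T];\R^d)$, jointly with $B$. If $m_k<m_*$ for all $k$, the convergence holds in probability.
\end{maintheorem}

The case $m_k=0$ is an averaging principle without convexity. If nothing depends on $x$, the theorem gives the central and non-central limit theorems for additive functionals of \eqref{frozen}. If $b=-y$, the response rank is the Hermite rank. We then recover the effective dynamics of \cite{GL} for smooth coefficients, with no excluded ranks.

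The first obstacle is the relaxation of the frozen equation. Under a dissipativity condition like ours, Hairer \cite{Hai} proved convergence to equilibrium at an algebraic rate. Panloup and Richard \cite{PR} obtained a stretched exponential rate for drifts which expand nowhere. Li and Sieber \cite{LS} obtained an exponential rate when the expansion is small, and asked whether there is a threshold beyond which this fails. For smooth drifts and total variation distance, there is none.

\begin{maintheorem}[Exponential ergodicity and smooth response]\label{thmB}
Let $H\in(0,1)\setminus\{\frac12\}$ and let Assumption~\ref{ass} hold. Fix $x$ and $\theta$, and let $y$ solve \eqref{frozen} with a two-sided fBM. Suppose that $y_0$ is integrable, and conditionally independent of $B$ given $(B_s)_{s\le0}$. Then the law of $(y_{t+s},B_{t+s}-B_t)_{s\ge0}$ is within total variation distance $Ce^{-ct}(1+\E|y_0|)$ of a stationary law. Neither this law nor the constants $C,c>0$ depend on $y_0$. Moreover, the response functions $\bar f_k$ are smooth in $(x,\theta)$.
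\end{maintheorem}

To prove these theorems we write $B$ as a superposition of independent pulses and separate a small part with short memory. We call the rest the environment. Given the environment, the fast motion is a Markov chain which mixes exponentially, with constants that do not depend on the environment (\S\ref{sec:frozen}). The Poisson equation can therefore be solved conditionally. This replaces the fast variable by a martingale, a drift, and a random vector field which depends on the environment alone.

That vector field carries all the long memory. In \S\ref{sec:lift} we show that its memory is governed by the response rank, and we estimate its iterated sums. In \S\ref{sec:hom} we treat it as a rough path with values in a function space, as Kelly and Melbourne did for chaotic noise \cite{KM}, and identify the limit by a martingale problem.

\subsection*{Notation}
\begin{itemize}
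\item $x_{s,t}=x_t-x_s$, and $H^*(m)=m(H-1)+1$. Thus $H^*(m)>\frac12$ exactly when $m<m_*$.
\item $\|\cdot\|_p$ is the $L^p(\Omega)$ norm. Estimates in $L^p$ are claimed for every $2\le p<\infty$ unless we say otherwise. For random variables, $O(\cdot)$ refers to these norms.
\item $\C_0$ is the space of continuous paths $[0,1]\to\R^{d'}$ starting at $0$, with supremum norm $|\cdot|$.
\item The constants $C,c,q$, and those implicit in $\lesssim$, may depend on $p$, on $T$, on the coefficients and on the order of a derivative. They do not depend on $\epsilon\in(0,\frac12]$.
\end{itemize}

\section{Preliminaries}

We write $\wick{\zeta^{\otimes m}}$ for the Wick power of a centred Gaussian vector $\zeta$. We use the product and diagram formulas for Wick powers, and the equivalence of all $L^p$ norms on a finite sum of Wiener chaoses. Conditioning a Wick product on jointly Gaussian variables replaces each factor by its conditional expectation. For these facts see \cite{Jan}. We also use the Gaussian Poincar\'e inequality \cite{Pis} and Burkholder's inequality in the forms
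\begin{equation}\label{tools}
\|G-\E G\|_p\le C_p\big\||\mathcal DG|\big\|_p,\qquad
\Big\|\sum_i d_i\Big\|_p\le C_p\Big(\sum_i\|d_i\|_p^2\Big)^{1/2}.
\end{equation}
Here $|\mathcal DG|$ is the Hilbert norm of the Malliavin derivative, and the $d_i$ are martingale differences with values in a Hilbert space.

\subsection{Hermite processes}

For an integer $0\le m<m_*$, set
\begin{equation}\label{hermite}
Z^m_t=\lim_{\epsilon\to0}\ \epsilon^{1-m}\sum_{0\le j<t/\epsilon}\wick{(B_{j\epsilon,(j+1)\epsilon})^{\otimes m}}\qquad\text{in }L^2 .
\end{equation}
To see that the limit exists, let $m\ge1$, so that $H>\frac12$. Average the kernel $H(2H-1)|u-v|^{2H-2}$ over the cells of an $\epsilon\times\epsilon'$ grid. The inner product of two approximations is a constant times the integral of the $m$th power of this average. Since $m(2-2H)<1$, the kernel is in $L^m_{\rm loc}(\R^2)$, and the averages converge to it in that space. The approximations are therefore Cauchy.

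The same computation gives $\|Z^m_{s,t}\|_p\lesssim|t-s|^{H^*(m)}$, so $Z^m$ is H\"older continuous of some order above $\frac12$. For $d'=1$ it is a multiple of the Hermite process of \cite{DM,Taq}.

\subsection{Pulse decomposition of the noise}\label{sec:pulses}

A \emph{pulse} is a point $(s,r)\in\R\times(0,\infty)$, which we identify with the interval $[s,s+r]$. Let $W$ be an $\R^{d'}$-valued Gaussian white noise on the set of pulses, with an intensity $\nu$ given below. The representations of fBM by pulses are known, see \cite{KT} for $H>\frac12$ and \cite{Tak} for $H<\frac12$. We use them to split $B$ into an \emph{environment} $\eta_j\in\C_0$ and independent \emph{innovations} $\xi_j$, where $j\in\mathbb Z$.

\medskip\noindent\textbf{The case $H>\frac12$.}
Let $\nu=H(2H-1)(2-2H)(3-2H)\,r^{2H-4}\,ds\,dr$. The set of pulses containing both $u$ and $v$ has measure $H(2H-1)|u-v|^{2H-2}$. Hence
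\[
B_{u,v}=\int \big|[u,v]\cap[s,s+r]\big|\,W(ds\,dr)
\]
defines an fBM. Let $h\in(0,1)$ be the constant fixed in \eqref{h}. Let $\Delta_j$ be the set of pulses of length at least $h/2$ contained in $[j+1-h,j+1]$. For $t\in[0,1]$ put
\[
\xi_j=\frac{W(\Delta_j)}{\nu(\Delta_j)^{1/2}},\qquad
\Phi(t)=\frac1{\nu(\Delta_0)^{1/2}}\int_{\Delta_0}\big|[0,t]\cap[s,s+r]\big|\,d\nu ,
\]
and define $\eta_j$ by
\begin{equation}\label{split1}
B_{j,j+t}=\eta_j(t)+\Phi(t)\xi_j .
\end{equation}
The function $\Phi$ is non-decreasing, it vanishes on $[0,1-h]$, and $\Phi(1)>0$. Let $\cH$ be generated by the variables $W(\phi)$ with $\phi$ orthogonal to every $\one_{\Delta_j}$. The $\eta_j$ are $\cH$-measurable. The $\xi_j$ are independent standard Gaussian vectors, independent of $\cH$.

\medskip\noindent\textbf{The case $H<\frac12$.}
Let $c_H=H(1-2H)$ and consider the process with increments
\begin{equation}\label{takenaka}
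\eta_{u,v}=\int\big(\one_{[s,s+r]}(v)-\one_{[s,s+r]}(u)\big)\,W(ds\,dr).
\end{equation}
For an intensity $k(r)\,ds\,dr$, each component has variance $2\int(r\wedge|u-v|)k(r)dr$. The choice $k=c_Hr^{2H-2}$ gives an fBM. The choice $k=c_He^{-r}$ gives the increments of the stationary solution of
\[
dU=-U\,dt+\varsigma\,d\beta,\qquad \varsigma=\sqrt{2c_H},
\]
where $\beta$ is a Wiener process. We take $\nu=c_H(r^{2H-2}-e^{-r})\,ds\,dr$, which is non-negative, and we take $\beta$ independent of $W$. With $\eta_j(t)=\eta_{j,j+t}$, the formula
\begin{equation}\label{split2}
B_{j,j+t}=\eta_j(t)+U_{j,j+t},\qquad t\in[0,1],
\end{equation}
then defines an fBM. Put $\cH=\sigma(W)$ and $\xi_j=(\beta_{j,j+t})_{t\in[0,1]}$.

\medskip
In both cases we use the following $\sigma$-algebras, for $j\in\mathbb Z$ and $l\ge1$:
\begin{itemize}
\item $\F_j$ is generated by $W$ on $\{s<j\}$ and by the $\xi_i$ with $i<j$;
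\item $\K_l$ is generated by $W$ on $\{r>l\}$;
\item $\G_j=\cH\vee\sigma(\xi_i:i<j)$.
\end{itemize}
Then $\F_j\vee\K_l\subset\G_j$, the innovation $\xi_j$ is independent of $\G_j$, and $\eta_j,\xi_j$ are $\F_{j+1}$-measurable. Conditional expectations given $\F_i$ and given $\F_j\vee\K_l$ commute, since both restrict a noise with independent values to a subset. The unit time shift is a Bernoulli shift, so all its powers are ergodic. We denote the shift of a random variable $F$ by $j$ time units by $F_j$.

At large scales $B$ is determined by the long pulses. Integrating over $r\le\ell/\epsilon$, we find for $t\le T$ and $\epsilon\le\ell\le1$ that
\begin{equation}\label{long}
\epsilon^H\big\|B_{t/\epsilon}-\E[B_{t/\epsilon}\,|\,\K_{\ell/\epsilon}]\big\|_2\lesssim
\begin{cases}\ell^{H-1/2},&H>\frac12,\\ \ell^H,&H<\frac12.\end{cases}
\end{equation}

Put $\zeta_j=\eta_j(1)$. For $H>\frac12$ this sequence has covariance $\rho(i-j)\,\mathrm{Id}$, where $\rho(j)\sim H(2H-1)|j|^{2H-2}$. Off the diagonal this is also the covariance of $(B_{j,j+1})_j$. Moreover $\wick{\zeta_j^{\otimes m}}=\E[\wick{B_{j,j+1}^{\otimes m}}\,|\,\cH]$. By Pythagoras' theorem,
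\begin{equation}\label{samelimit}
\Big\|\sum_{0\le j<n}\big(\wick{B_{j,j+1}^{\otimes m}}-\wick{\zeta_j^{\otimes m}}\big)\Big\|_2^2\lesssim n .
\end{equation}

The next lemma says that old or long pulses act, near time $0$, like a small constant force. It plays the role of the locally independent decompositions in \cite{Hai,GL}.

\begin{lemma}\label{remote}
Let $H>\frac12$ and let $l\ge2$ be an integer. Put $\bar\eta_j=\E[\eta_j\,|\,\F_{-l}\vee\K_l]$ and $\bar\zeta=\bar\eta_0(1)$. Then, for all $i\ge0$,
\[
\|\bar\zeta\|_p\lesssim l^{H-1},\qquad \Big\|\sup_{t\le1}|\bar\eta_{-i}(t)-t\bar\zeta|\Big\|_p\lesssim(1+i)\,l^{H-3/2}.
\]
\end{lemma}
\begin{proof}
For $u\ge-l/2$, let $\phi(u)$ be the value of $W$ on the set of pulses which contain $u$ and satisfy $s<-l$ or $r>l$. All these pulses have length at least $l/2$. Therefore
\[
\E|\phi(u)|^2\lesssim\int_{l/2}^\infty r^{2H-3}dr\lesssim l^{2H-2},\qquad
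\E|\phi(u)-\phi(v)|^2\lesssim|u-v|\,l^{2H-3}.
\]
For $i\le l/2$ we have $\bar\eta_{-i}(t)=\int_0^t\phi(u-i)\,du$, and both bounds follow. For $i>l/2$, the left side of the second bound is $O(1)$ and its right side is at least $\frac12$.
\end{proof}

\subsection{Response rank}

The response rank is a dynamical counterpart of the power rank, introduced by Ho and Hsing \cite{HH} for functions of linear processes. We give three examples with $d'=1$.

\begin{remark}
\leavevmode
\begin{enumerate}
\item Let $b=-y$, and choose $\sigma$ so that the stationary solution $Y$ has variance one. Then $\pi^{x,\theta}=N(\sigma\theta,1)$. If $G=\sum_mc_mH_m$ is a Hermite expansion, then $\bar G(\theta)=\sum_mc_m(\sigma\theta)^m$. The two ranks thus agree.
\item Let $b$ be odd in $y$, as for a symmetric double well whose shape depends on $x$. If $f$ is centred and even in $y$, then $\bar f$ is even in $\theta$, so the rank is at least two. With $m=2$, the limit is a diffusion for $H\le\frac34$. For $H>\frac34$ it solves $dx=\frac12\partial_\theta^2\bar f(x,0)\,dZ^2$, where $Z^2$ is a Rosenblatt process.
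\item Let $d=1$, $b=\psi(x)-y$ and $f=G(y-\psi(x))$, where $\sigma$ is as in (1) and $G$ has Hermite rank above $m_*$. Then $y^{x,x'}_t-\psi(x')=Y_t+e^{-t}(\psi(x)-\psi(x'))$. Hence $\Sigma$ is constant, while
\[
a(x)=-\psi'(x)\int_0^\infty e^{-t}\,\E[G(Y_0)G'(Y_t)]\,dt .
\]
The integral is positive for $G=H_m+H_{m+1}$ with $m$ even. This drift is due to the feedback alone.
\end{enumerate}
\end{remark}

\subsection{Assumptions and conventions}

\begin{assumption}\label{ass}
\leavevmode
\begin{enumerate}
\item The matrix $\sigma$ is invertible.
\item The functions $b$ and $f_k$ are smooth. They, and each of their derivatives, are bounded by a polynomial in $|y|$, uniformly in $x$.
\item There are $L,C,\kappa>0$ such that $|D_yb|\le L$ and, for all $x,y,y'$,
\[
\langle b(x,y)-b(x,y'),y-y'\rangle\le C-\kappa|y-y'|^2 .
\]
\end{enumerate}
\end{assumption}

None of these constants has to be small. We have not tried to minimise the number of derivatives. We fix $h\in(0,1)$ such that
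\begin{equation}\label{h}
|\sigma|\,|\sigma^{-1}|\,Lhe^{Lh}\le\tfrac12 .
\end{equation}

\begin{convention}\label{conv}
In \S\ref{sec:lift} and \S\ref{sec:hom}, the $f_k$ vanish for $x$ outside a compact set. This is removed at the end of the proof. Multiplying $f_k$ by a function of $x$ preserves the rank condition.
\end{convention}

\section{The fast motion in a fixed environment}\label{sec:frozen}

Let the \emph{state} be $w=y$ if $H>\frac12$, and $w=(y,U)$ if $H<\frac12$. Consider $dy=b(x,y)dt+\sigma dB$. By \eqref{split1} and \eqref{split2}, its solution on $[j,j+1]$ is a function of $(x,\eta_j,w_j,\xi_j)$. For a fixed environment, $(w_j)$ is therefore a Markov chain. We write $\bE$ for the expectation over the innovations only. In \S\ref{sec:coupling} and \S\ref{sec:smooth} the $\eta_j$ are arbitrary deterministic elements of $\C_0$.

We start with an a priori bound. The function $v_t=y_{j+t}-\sigma B_{j,j+t}$ satisfies $\frac d{dt}|v|^2\le-\kappa|v|^2+C(1+|B_{j,j+t}|^2)$. Hence
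\begin{equation}\label{apriori}
|y_{j+t}|\le e^{-\kappa t/2}|y_j|+C\Big(1+\sup_{u\le1}|B_{j,j+u}|\Big),\qquad t\in[0,1].
\end{equation}
This remains true if $x$ depends on time. In particular \eqref{system} has a global solution. Iterating \eqref{apriori} gives
\begin{equation}\label{moments}
\bE\sup_{n\le t\le n+1}|w_t|^p\lesssim\Big(1+|w_0|+\max_{0\le i\le n}|\eta_i|\Big)^p,\qquad n\ge0 .
\end{equation}
Since $D_yb$ is bounded, Gronwall's inequality applies to the variational equations of every order. It shows that the solution on $[0,1]$ is smooth in $(x,\eta_0,w_0,\xi_0)$, and that each derivative is bounded by a polynomial in $|\eta_0|+|w_0|+|\xi_0|$.

\subsection{A uniform coupling}\label{sec:coupling}

The argument below is Harris' argument, in the form given in \cite{HM}. We obtain uniform constants by comparing the two solutions with each other, and not with the origin.

\begin{lemma}\label{coupling}
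There are $C$ and $\vartheta<1$, independent of $x$ and of the environment, such that the chains started from $w$ and $w'$ can be coupled with
\[
\mathbf P(w_n\ne w_n')\le C\vartheta^n(1+|w|+|w'|).
\]
\end{lemma}
\begin{proof}
\textbf{A.} Let $\mathcal V(w,w')=|y-y'|+4|\sigma|(|U|+|U'|)$, where the terms in $U$ are omitted if $H>\frac12$. Give both chains the same innovation. The difference $v=y-y'$ then solves $\dot v_t=b(x,y_t)-b(x,y'_t)-\sigma e^{-t}(U_0-U'_0)$. Differentiating $\sqrt{1+|v|^2}$ gives
\begin{equation}\label{twopoint}
|v_t|\le e^{-\kappa t}|v_0|+|\sigma||U_0-U_0'|+C,\qquad t\le1 .
\end{equation}
Also $\bE|U_1|\le e^{-1}|U_0|+C$. So there are $\lambda<1$ and $R_0$ such that $\bE\mathcal V(w_1,w_1')\le\lambda\mathcal V(w,w')$ whenever $\mathcal V(w,w')\ge R_0$.

\textbf{B.} Suppose that $\mathcal V(w,w')\le R_0$. Let $y^*$ be the value at time $1$ of the solution started from $y$ and driven by $\eta_0$ alone. Let $w^*=y^*$ if $H>\frac12$, and $w^*=(y^*,0)$ otherwise. By Gronwall's inequality,
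\begin{equation}\label{near}
\bE|w_1-w^*|+\bE|w_1'-w^*|\le C .
\end{equation}
We claim that the laws of $w_1$ and $w_1'$ both dominate a fixed multiple of Lebesgue measure on the unit ball $\mathcal O$ around $w^*$. The proof is the same for both, and uses the following observation. Let $\Psi\colon\R^k\to\R^k$ be $C$-Lipschitz, and suppose that the image of $\{|\cdot|\le C\}$ contains $\mathcal O$. Then $|E|\le C^k\,|\Psi^{-1}(E)\cap\{|\cdot|\le C\}|$ for Borel sets $E\subset\mathcal O$. The image under $\Psi$ of a fixed non-degenerate Gaussian law therefore has the required lower bound.

Let $H>\frac12$. We have $|\partial_\xi y_t|\le e^{Lh}|\sigma|\Phi(1)$ and $\partial_\xi y_1=\Phi(1)\sigma+\int_{1-h}^1D_yb\,\partial_\xi y_t\,dt$. By \eqref{h},
\begin{equation}\label{diffeo}
\big|\Phi(1)^{-1}\sigma^{-1}\partial_\xi y_1-\mathrm{Id}\big|\le\tfrac12 .
\end{equation}
Thus $\xi_0\mapsto y_1$ is a diffeomorphism, bi-Lipschitz with fixed constants. Its value at $0$ is within a fixed distance of $y^*$, and the claim follows.

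Let $H<\frac12$. Let $\chi$ equal $1$ on $[h',1-h']$, vanish at $0$ and $1$, and be linear in between. Projecting the innovation onto two Cameron--Martin directions, we write
\[
U_t=e^{-t}U_0+\chi(t)G_1+tG_2+U^\perp_t,\qquad t\in[0,1].
\]
Here $(G_1,G_2)$ is a non-degenerate Gaussian vector independent of $U^\perp$. Fix $U^\perp$ in an event $\{|U^\perp|\le C\}$ of probability at least $\frac12$. The map $(G_1,G_2)\mapsto w_1$ has a fixed Lipschitz constant. Given a target in $\mathcal O$, its $U$-coordinate determines a bounded $G_2$. With this $G_2$ and with $G_1=0$, the coordinate $y_1$ misses its target by a bounded vector $v^\circ$.

Let $v_t(e)$ be the change in $y_t$ caused by taking $\sigma G_1=e$. We use Gronwall's inequality on the two slopes of $\chi$, and \eqref{twopoint} on its plateau:
\[
|v_{h'}|\le e^{Lh'}|e|,\qquad |v_{1-h'}|\le e^{-\kappa(1-2h')}|v_{h'}|+C,
\]
\[
|v_1+e-v_{1-h'}|\le Lh'e^{Lh'}\big(|v_{1-h'}|+|e|\big).
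\]
For a small fixed $h'$ we get $|v_1(e)+e|\le\lambda'|e|+C$ with $\lambda'<1$. By Brouwer's theorem, $e\mapsto e+v_1(e)-v^\circ$ has a fixed point in a ball of fixed radius. The target is thus reached with bounded $(G_1,G_2)$, which proves the claim.

\textbf{C.} Put $\mathsf d(w,w')=\one_{w\ne w'}(K+\mathcal V(w,w'))$. If $w=w'$ or $\mathcal V\ge R_0$, use the same innovation for both chains. Otherwise use a maximal coupling. In that case part B and \eqref{near} give $\bE\,\mathsf d(w_1,w_1')\le(1-c)K+C$, which is at most $(1-\frac c2)K$ for large $K$. Together with part A, this gives $\bE\,\mathsf d(w_1,w_1')\le\vartheta\,\mathsf d(w,w')$ in all cases, with $\vartheta<1$. The lemma follows by iteration.
\end{proof}

Write $\cN=1+|w|+|w'|+\max_{0\le i\le n}|\eta_i|$. Lemma~\ref{coupling}, \eqref{moments} and the Cauchy--Schwarz inequality give
\begin{equation}\label{weighted}
|\bE g(w_n)-\bE g(w_n')|\lesssim\vartheta^{n/2}\cN^{q+1}\qquad\text{if }|g|\le(1+|\cdot|)^q .
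\end{equation}

\subsection{Smooth dependence on the environment}\label{sec:smooth}

Call a function $g(x,\eta,w)$, with $\eta\in\C_0$, \emph{admissible} if it is smooth and its Fr\'echet derivative of each order $r\ge0$ is bounded by a polynomial in $|\eta|+|w|$. For the chain with $w_0=w$, set
\[
T_ng(x,\eta_0,\dots,\eta_n,w)=\bE\,g(x,\eta_n,w_n).
\]
This is a smooth function. We give its domain the maximum norm.

\begin{proposition}\label{smooth}
Let $g$ be admissible and $r\ge0$. With $D$ denoting the derivative in all the variables,
\[
\big|D^r\big(T_ng(x,\eta_0,\dots,\eta_n,w)-T_ng(x,\eta_0,\dots,\eta_n,w')\big)\big|\le Ce^{-cn}\cN^q .
\]
The constants depend on $g$ only through the bounds on finitely many of its derivatives.
\end{proposition}
\begin{proof}
Derivatives of the trajectories may grow exponentially. We therefore differentiate their density, and first prove that
\begin{equation}\label{poly}
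|D^rT_ng|\lesssim\big((1+n)\cN\big)^q .
\end{equation}
By polarisation it suffices to differentiate along a line of unit speed. We denote this derivative by $\partial_\lambda$.

Let $H>\frac12$. By \eqref{diffeo} the chain has the transition density
\[
k(x,\eta,y,y')=(2\pi)^{-d'/2}e^{-|\Xi|^2/2}\,|\det\partial_{y'}\Xi|,
\]
where $\Xi(x,\eta,y,y')$ is the innovation leading from $y$ to $y'$. By \eqref{diffeo} and the implicit function theorem, each derivative of $\log k$ is bounded by a polynomial in $|\eta|+|y|+|\Xi|$. We have $T_ng=\int g\,e^{\mathcal L}\,dy_1\cdots dy_n$ with $\mathcal L=\sum_{j<n}\log k(x,\eta_j,y_j,y_{j+1})$. By \eqref{moments}, all moments of $\partial_\lambda^i\mathcal L$, $i\ge1$, are polynomial in $n$ and $\cN$.

Let $H<\frac12$. Concatenate the $\eta_j$ into a continuous path $\eta$ on $[0,n]$, and define $\omega$ by the first of the identities
\[
y_t=y_0+\sigma\big(\eta(t)+\varsigma\omega_t\big),\qquad U_t=U_0+\varsigma\omega_t-\int_0^t\sigma^{-1}b(x,y_s)\,ds .
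\]
The second follows from the equation for $y$. Then $d\omega=\mathsf b_t\,dt+d\beta$, where $\mathsf b_t=\varsigma^{-1}(\sigma^{-1}b(x,y_t)-U_t)$. The drift $\mathsf b$ is a Lipschitz functional of the path $\omega$. By Girsanov's theorem for drifts of linear growth \cite[Corollary 3.5.16]{KS}, the law of $\omega$ has density $e^{\mathcal L}$ with respect to Wiener measure, where $\mathcal L=\int_0^n\mathsf b\,d\omega-\frac12\int_0^n|\mathsf b|^2dt$.

For fixed $\omega$ and $i\ge1$, the two identities bound $\partial^i_\lambda w_t$ and $\partial_\lambda^i\mathsf b_t$ by $C(1+n)^{i+1}(1+\sup_{s\le n}|y_s|)^q$. Moreover
\[
\partial_\lambda^i\mathcal L=\int_0^n\partial_\lambda^i\mathsf b\,d\beta-\frac12\sum_{0<k<i}\binom ik\int_0^n\langle\partial_\lambda^k\mathsf b,\partial_\lambda^{i-k}\mathsf b\rangle\,dt .
\]
Under the law of the chain, all moments of $\partial_\lambda^i\mathcal L$ are again polynomial in $n$ and $\cN$.

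In both cases $\partial_\lambda^r(ge^{\mathcal L})$ is $e^{\mathcal L}$ times a polynomial in $g$, its derivatives, and the derivatives of $\mathcal L$. The integral of its absolute value satisfies the bound \eqref{poly}, locally uniformly in $\lambda$ and for every $r$. By Fubini's theorem we may differentiate under the integral, and \eqref{poly} follows.

Now let $\phi$ be the restriction of the difference in the statement to a segment of unit length. By \eqref{weighted}, $|\phi|_\infty\lesssim\vartheta^{n/2}\cN^q$. We conclude by \eqref{poly} and the Landau--Kolmogorov inequality
\[
|\phi^{(r)}|_\infty\le C_r|\phi|_\infty^{1/2}\big(|\phi|_\infty+|\phi^{(2r)}|_\infty\big)^{1/2}.\qedhere
\]
\end{proof}

\subsection{Conditional equilibria and proof of Theorem~\ref{thmB}}

From now on the environment is random again.

\begin{definition}
\leavevmode
\begin{enumerate}
\item A functional $F$ is \emph{quasi-local} if $F=\sum_{n\ge0}F^{[n]}(x,\eta_{-n},\dots,\eta_0)$, where for every $r\ge0$
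\[
|D^rF^{[n]}|\le Ce^{-cn}\Big(1+\max_{0\le i\le n}|\eta_{-i}|\Big)^q .
\]
\item An $\cH$-measurable random function $g(x,w,\xi)$ is \emph{tame} if its derivative in $(x,w)$ of each order $r\ge0$ is bounded by $\Lambda_r(1+|w|+|\xi|)^{q}$, where $\Lambda_r$ has all moments. It has \emph{size} $O(s)$ if $\|\Lambda_r\|_p\lesssim s$ for all $r$ and $p$.
\end{enumerate}
\end{definition}

Start the chain from $0$ at time $-n$. By \eqref{weighted}, its law at time $j$ converges as $n\to\infty$, for almost every environment and every $x$, in all polynomially weighted total variation norms. We call the limit $\mu^x_j$. The chain carries $\mu^x_j$ to $\mu^x_{j+1}$, and $\E\int|w|^p\mu_0^x(dw)\lesssim1$ by \eqref{apriori}.

\begin{corollary}\label{equilibria}
\leavevmode
\begin{enumerate}
\item If $g$ is admissible, then $F(x)=\int g(x,\eta_0,w)\mu_0^x(dw)$ is quasi-local. The function $T_lg(x,\eta_0,\dots,\eta_l,w)-F_l(x)$ is tame of size $O(e^{-cl})$.
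\item If $g$ is tame of size $O(s)$, then so is $\hat g(x)=\int\bE g(x,w,\xi_0)\mu_0^x(dw)$. For the chain started from $w$ at time $-n$, the function $\bE g(x,w_0,\xi_0)-\hat g(x)$ is tame of size $O(se^{-cn})$.
\end{enumerate}
\end{corollary}
\begin{proof}
Take $F^{[0]}=g(x,\eta_0,0)$ and
\[
F^{[n]}=T_ng(x,\eta_{-n},\dots,\eta_0,0)-T_{n-1}g(x,\eta_{-n+1},\dots,\eta_0,0).
\]
By the Markov property, $F^{[n]}=\bE[T_{n-1}g(\cdot,w')-T_{n-1}g(\cdot,0)]$, where $w'$ is reached from $0$ in one step. Proposition~\ref{smooth} and the chain rule give the required bound. Next,
\[
T_lg(\cdot,w)-F_l=T_lg(\cdot,w)-T_lg(\cdot,0)-\sum_{n>l}F^{[n]}_l ,
\]
and $\|\max_{i\le n}|\eta_i|\|_p\lesssim1+n$. This proves (1). For (2), fix the environment and divide $\bE g(x,w,\xi_0)$ by the largest of the finitely many $\Lambda_r$ that are needed. Then apply the same deterministic bounds.
\end{proof}

For an observable $f$ as in Assumption~\ref{ass}(2), the function $g_f(x,\eta_0,w)=\bE\int_0^1f(x,y_t)\,dt$ is admissible. The quasi-local functional \emph{attached to} $f$ is
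\begin{equation}\label{attached}
F(x)=\int g_f(x,\eta_0,w)\,\mu_0^x(dw).
\end{equation}
We write $\eta+\theta$ for the environment $(\eta_j(t)+\theta t)_j$.

\begin{proof}[Proof of Theorem~\ref{thmB}]
Equation \eqref{frozen} is the chain in the environment $\eta+\theta$, to which all of the above applies. By stationarity of the increments of $B$, we may start the solution at time $-t$ and observe it from time $0$. We realise its initial value as a function of the earlier increments of $B$ and an independent uniform variable.

Let $j=\lceil-t\rceil$. Given $\cH$, the state $w_j$ is independent of $(\xi_i)_{i\ge j}$. By \eqref{apriori}, $\E|w_j|\lesssim1+\E|y_{-t}|$. Given $\cH$, we couple this chain with one started from $\mu_j^x$. By Lemma~\ref{coupling}, they disagree at time $0$ with probability at most $Ce^{-ct}(1+\E|y_{-t}|)$. The pair $(y_s,B_{0,s})_{s\ge0}$ is a function of $w_0$, the environment and $(\xi_i)_{i\ge0}$, so the total variation bound follows.

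The limit is obtained by drawing $w_0$ from $\mu_0^x$, independently of $(\xi_i)_{i\ge0}$. It is stationary in continuous time because $t$ tends to infinity through all real values. By this stationarity,
\begin{equation}\label{response}
\bar f(x,\theta)=\E F(x,\eta+\theta),
\end{equation}
with $F$ as in \eqref{attached}. Since $F$ is quasi-local, $\bar f$ is smooth. Its derivatives at $\theta=0$ are bounded in $x$.
\end{proof}

\section{Lifted sums of functionals of the environment}\label{sec:lift}

Fix any integer $s_0>\frac d2+2$. Let $\sH=H^{s_0}(\R^d;\R^d)\oplus\R^d$ be the Hilbert space of Sobolev vector fields plus constant ones. It embeds in $\C_b^2$. We regard an element $\Xi$ of the Hilbert tensor product $\sH\otimes\sH$ as a matrix-valued function $\Xi(x,x')$, and define $\partial\Xi$ as in \eqref{coeff}. Thus $\partial(v\otimes v')=Dv'\,v$, and $\partial$ is a bounded map from $\sH\otimes\sH$ to $\C_b^1$. We write $(v\otimes v')^\top=v'\otimes v$.

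\subsection{Conditional estimates}

A quasi-local $F$ has \emph{rank at least $m$} if $D_\theta^r\E F(x,\eta+\theta)|_{\theta=0}=0$ for all $x$ and all $r<m$. In this subsection $F$ is quasi-local, has compact support in $x$, and has rank at least $m$ for some integer $m>m_*$. We write $S_J=\sum_{j\in J}F_j$ and $S_n=S_{[0,n)}$, and we take norms in $\sH$.

\begin{lemma}\label{MW}
There is $\varrho\in(0,\frac12)$ such that $\|\E[S_n\,|\,\F_0\vee\K_n]\|_p\lesssim n^{1/2-\varrho}$.
\end{lemma}
\begin{proof}
The $x$-derivatives of $F$ satisfy the same assumptions as $F$. By Minkowski's inequality it suffices to prove the bound at a fixed $x$, uniformly in $x$.

Let $H>\frac12$. With the notation of Lemma~\ref{remote}, $\tilde\eta=\eta-\bar\eta$ is independent of $\F_{-l}\vee\K_l$. Put $\varphi(\theta)=\E F(\tilde\eta+\theta)$. Its derivatives grow at most polynomially, uniformly in $l$. The mean value theorem, applied to each $F^{[n]}$, and Lemma~\ref{remote} give
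\[
\Big\|D_\theta^rF(\eta+\theta)\big|_{\theta=0}-D_\theta^rF(\tilde\eta+\theta)\big|_{\theta=\bar\zeta}\Big\|_p\lesssim\sum_ne^{-cn}(1+n)^q\,l^{H-3/2}\lesssim l^{H-3/2}.
\]
Taking conditional and unconditional expectations, we get
\[
\E[F\,|\,\F_{-l}\vee\K_l]=\varphi(\bar\zeta)+O(l^{H-3/2}),\qquad \E D^r\varphi(\bar\zeta)=O(l^{H-3/2})\quad(r<m).
\]
By \eqref{tools}, $\|D^r\varphi(\bar\zeta)\|_p\lesssim|\E D^r\varphi(\bar\zeta)|+l^{H-1}\|D^{r+1}\varphi(\bar\zeta)\|_p$. Using this for $r=0,\dots,m-1$ yields
\[
\|\E[F\,|\,\F_{-l}\vee\K_l]\|_p\lesssim l^{m(H-1)}+l^{H-3/2}.
\]
Both exponents are less than $-\frac12$. For $2\le l<n$ we have $\K_n\subset\K_l$, so the same bound holds for $\E[F_l\,|\,\F_0\vee\K_n]$. We sum over $l$.

Let $H<\frac12$. Here we use only that $\E F=0$. Let $\mathsf n_i$ be the derivative of $S_n$ in $\eta_i$, a random measure on $[0,1]$. By quasi-locality, its total variation is $O(1)$ for $0\le i<n$ and $O(e^{-c|i|})$ for $i<0$. It vanishes for $i\ge n$. By \eqref{takenaka},
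\[
\mathcal D_{s,r}S_n=\sum_i\int e_i(t)\,\mathsf n_i(dt),\qquad e_i(t)=\one_{[s,s+r]}(i+t)-\one_{[s,s+r]}(i).
\]
The function $e_i$ vanishes unless the pulse starts or ends in $[i,i+1]$. For almost every pulse, at most two indices $i$ therefore contribute.

Let $E=\{s<0\}\cup\{r>n\}$. For $1\le i<n$, a pulse in $E$ with $e_i\ne0$ has length at least $i$. Hence $\int_Ee_i(t)^2d\nu\lesssim i^{2H-1}$. For $i\le0$ this integral is at most $1$. The Malliavin derivative of $\E[S_n\,|\,\F_0\vee\K_n]$ is the conditional expectation of $\one_E\mathcal DS_n$. So \eqref{tools} gives
\[
\|\E[S_n\,|\,\F_0\vee\K_n]\|_p^2\lesssim\big\||\one_E\mathcal DS_n|\big\|_p^2\lesssim1+\sum_{1\le i<n}i^{2H-1}\lesssim n^{2H}.\qedhere
\]
\end{proof}

This is a condition of Maxwell--Woodroofe type \cite{MW}. The dyadic arguments which follow are those of \cite{PU} and of stochastic sewing \cite{Le}. To \emph{cut} an interval of integers into pieces of a given length, we start from its left end and allow the last piece to be shorter. For a piece $J$ of the cut with length $2^{k+1}$, we write $J^-$ for its first $2^k$ points and $J^+$ for the others.

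\begin{lemma}\label{sums}
For all $n,K\ge1$,
\[
\|S_n\|_p\lesssim\sqrt n,\qquad \|\E[S_n\,|\,\F_0\vee\K_K]\|_p\lesssim\sqrt n\,(n\wedge K)^{-\varrho}.
\]
\end{lemma}
\begin{proof}
We prove the second bound. By Lemma~\ref{MW} and the tower property, we may assume that $K=2^{k_0}<n$. Put $\hat S_J=\E[S_J\,|\,\F_0\vee\K_K]$. Since the conditional expectations commute, $\hat S_J$ is $\F_{\max J+1}$-measurable and $\|\E[\hat S_J\,|\,\F_{\min J}]\|_p\lesssim|J|^{1/2-\varrho}$. If $|J|\le K$, Lemma~\ref{MW} also gives $\|\hat S_J\|_p\lesssim K^{1/2-\varrho}$.

Let $Q_k=\sum_J\E[\hat S_J\,|\,\F_{\min J}]$, where $J$ runs over the cut of $[0,n)$ into pieces of length $2^k$. Both $\hat S_{[0,n)}-Q_{k_0}$ and
\[
Q_k-Q_{k+1}=\sum_J\big(\E[\hat S_{J^+}\,|\,\F_{\min J^+}]-\E[\hat S_{J^+}\,|\,\F_{\min J}]\big)
\]
are sums of martingale differences. By \eqref{tools} their norms are at most $C\sqrt nK^{-\varrho}$ and $C\sqrt n\,2^{-k\varrho}$. When $2^k\ge n$, we have $\|Q_k\|_p\lesssim n^{1/2-\varrho}$. Summing over $k\ge k_0$ proves the second bound. The first follows in the same way, with $k_0=0$ and $S_J$ in place of $\hat S_J$.
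\end{proof}

\subsection{Moments of iterated sums}

Let $F^k$ be attached to $f_k$, and let $F$ be attached to $f=\sum_{m_k>m_*}f_k$. The mean of $\wick{\zeta_0^{\otimes m}}$ in the environment $\eta+\theta$ is $\theta^{\otimes m}$. By \eqref{response}, the quasi-local functional
\[
F^{k,\sharp}=F^k-\sum_{0\le m\le m_*}\frac1{m!}D^m_\theta\bar f_k(\cdot,0)\,\wick{\zeta_0^{\otimes m}}
\]
has rank above $m_*$. It equals $F^k$ if $m_k>m_*$. Put $\delta=\sqrt\epsilon$ and $c^\epsilon_k=\delta\,\alpha(\epsilon,m_k)$. Then $c^\epsilon_k=1$ if $m_k>m_*$, and $c^\epsilon_k\to0$ otherwise. We have
\begin{equation}\label{decomp}
\delta\sum_kc_k^\epsilon F^k_j=v^Z_j+v^C_j+v^S_j ,
\end{equation}
where the Hermite, critical and short memory parts are
\[
v_j^Z=\sum_{m<m_*}\epsilon^{H^*(m)}V_m^\epsilon\,\wick{\zeta_j^{\otimes m}},\qquad
v_j^C=\sqrt{\frac{\epsilon}{|\ln\epsilon|}}\;V^\epsilon_{m_*}\,\wick{\zeta_j^{\otimes m_*}},\qquad
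v_j^S=\delta\sum_kc_k^\epsilon F_j^{k,\sharp}.
\]
Here $v^C=0$ if $m_*$ is not an integer, and
\[
V_m^\epsilon=\frac1{m!}\sum_{k:\,m_k\le m}\frac{\alpha(\epsilon,m_k)}{\alpha(\epsilon,m)}\,D_\theta^m\bar f_k(\cdot,0)\ \longrightarrow\ V_m\quad\text{in }\sH .
\]
We also write $v^W=v^S+v^C$.

For labels $\pp,\qq$ and an interval $I$ of integers, set
\[
X^\pp_I=\sum_{j\in I}v_j^\pp,\qquad \XX_I^{\pp\qq}=\sum_{i,j\in I,\ i<j}v_i^\pp\otimes v_j^\qq .
\]
We use two identities. The first is
\begin{equation}\label{parts}
\XX_I^{\pp\qq}+(\XX_I^{\qq\pp})^\top=X_I^\pp\otimes X_I^\qq-\sum_{j\in I}v_j^\pp\otimes v_j^\qq .
\end{equation}
In the second, $J$ runs over the cut of $I$ into pieces of length $2^{k+1}$:
\begin{equation}\label{dyadic}
\XX_I^{\pp\qq}=\sum_{k:\,2^k<|I|}L_k^{\pp\qq},\qquad L_k^{\pp\qq}=\sum_JX^\pp_{J^-}\otimes X^\qq_{J^+}.
\end{equation}
It holds because each pair $i<j$ lies in exactly one set $J^-\times J^+$. Let $\gamma_0=\min_{m<m_*}H^*(m)$, which lies in $(\frac12,1]$.

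\begin{proposition}\label{liftmoments}
Let $\tau=\epsilon|I|\le T+1$ and $\pp,\qq\in\{S,C\}$. Then
\[
\|X_I^Z\|_p\lesssim\tau^{\gamma_0},\qquad\|X_I^\pp\|_p\lesssim\tau^{1/2},\qquad\|\XX_I^{\pp\qq}\|_p\lesssim\tau .
\]
\end{proposition}
\begin{proof}
For $m\ge1$, the sum $\sum_{i,j\in I}|\rho(i-j)|^m$ is $O(|I|^{2H^*(m)})$ if $m<m_*$, and $O(|I|\ln(1+|I|))$ if $m=m_*$. With the equivalence of norms and Lemma~\ref{sums}, this gives the first two bounds.

Let $\qq=S$. In $L_k^{\pp S}$ we split $X^S_{J^+}$ into its conditional expectation given $\F_{\min J^+}$ and the remainder. The remainders give a sum of martingale differences. Hence
\[
\|L_k^{\pp S}\|_p\lesssim\frac{|I|}{2^k}\,\epsilon\,2^{k(1-\varrho)}+\Big(\frac{|I|}{2^k}\Big)^{1/2}\epsilon\,2^k ,
\]
and the sum over $k$ is $O(\tau)$. The pair $(S,C)$ then follows from \eqref{parts}.

For $(C,C)$ it suffices to bound the second moment. In a diagram with four vertices of degree $m=m_*$, complementary pairs of vertices are joined by the same number of edges. Write $\rho_{ab}=|\rho(i_a-i_b)|$. The value of a diagram is then at most
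\[
(\rho_{12}\rho_{34})^{n_1}(\rho_{13}\rho_{24})^{n_2}(\rho_{14}\rho_{23})^{n_3}\le(\rho_{12}\rho_{34})^m+(\rho_{13}\rho_{24})^m+(\rho_{14}\rho_{23})^m,
\]
because $n_1+n_2+n_3=m$. Summing over $I^4$ gives $O(|I|^2\ln^2(1+|I|))$, as required.
\end{proof}

\subsection{Conditional limits of iterated sums}

\begin{proposition}\label{liftlimits}
The tensors $\Gamma_n=\frac1n\E\sum_{0\le i<j<n}F_i\otimes F_j$ converge in $\sH\otimes\sH$ to a limit $\Gamma$. Let $I$ depend on $\epsilon$, with $\epsilon|I|\to\tau>0$. Fix $\ell>0$ and put $\E_\epsilon=\E[\,\cdot\,|\,\F_{\min I}\vee\K_{\ell/\epsilon}]$. Then, in $L^1$,
\[
\E_\epsilon X_I^W\to0,\qquad \E_\epsilon\XX_I^{WW}\to\tau(\Gamma+A_*),\qquad\sum_{j\in I}v_j^W\otimes v_j^W\to\tau\,\E[F_0\otimes F_0].
\]
\end{proposition}
\begin{proof}
By stationarity we may take $I=[0,n)$. In this proof the constants may depend on $\ell$. Each $v_j^C$ is $O(\delta|\ln\epsilon|^{-1/2})$, so the last limit follows from the ergodic theorem.

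\textbf{A. Short memory.} Lemma~\ref{sums} gives $\E_\epsilon X^S_I\to0$. Let $\pp\in\{S,C\}$. Conditioning each term of $L_k^{\pp S}$ on $\F_{\min J^+}\vee\K_{\ell/\epsilon}$, we get $\|\E_\epsilon L_k^{\pp S}\|_1\lesssim2^{-k\varrho}$. Let $K$ be a power of two. The levels with $2^k\ge K$ thus contribute $O(K^{-\varrho})$.

The other levels add up to $\sum_J\XX^{\pp S}_J$, where $J$ runs over the cut of $I$ into pieces of length $K$. For $\pp=C$ this sum tends to $0$. For $\pp=S$ it tends to $\tau\Gamma_K$ by the ergodic theorem. The same argument, with $\E$ in place of $\E_\epsilon$, gives $\limsup_n|\Gamma_n-\Gamma_K|\lesssim K^{-\varrho}$. Hence $\Gamma$ exists, $\E_\epsilon\XX_I^{SS}\to\tau\Gamma$, and $\E_\epsilon\XX_I^{CS}\to0$.

\textbf{B. The critical part.} Let $m=m_*$ be an integer, so that $H-1=-\frac1{2m}$. Put $\bar\zeta_j=\E_\epsilon\zeta_j$. By Lemma~\ref{remote}, $\|\bar\zeta_j\|_p\lesssim(1+j)^{-1/(2m)}$ for $j\in I$. Hence $\|\E_\epsilon X^C_I\|_2\lesssim\sqrt{\epsilon n/|\ln\epsilon|}\to0$.

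By the product formula, $\E_\epsilon[\wick{\zeta_i^{\otimes m}}\otimes\wick{\zeta_j^{\otimes m}}]$ is a sum of terms indexed by $0\le k\le m$. The $k$th term is $\rho(i-j)^k$ times a fixed linear image of $\wick{\bar\zeta_i^{\otimes(m-k)}\otimes\bar\zeta_j^{\otimes(m-k)}}$. For $k<m$ the total contribution is at most a constant times
\[
\sum_{i,j<n}(1+|i-j|)^{-k/m}\big((1+i)(1+j)\big)^{-(m-k)/(2m)}\lesssim n .
\]
This vanishes after multiplication by $\epsilon/|\ln\epsilon|$. The term $k=m$ is deterministic. Since $\sum_{0\le i<j<n}\rho(i-j)^m\sim(H(2H-1))^m\,n\ln n$, we obtain $\E_\epsilon\XX^{CC}_I\to\tau A_*$.

\textbf{C. The cross term.} By \eqref{parts} and part A, it remains to prove that $\E_\epsilon[X_I^S\otimes X_I^C]\to0$. Fix $K$ and let $\hat X=\E[X_I^C\,|\,\K_K]$. The sequences $\zeta_j$ and $\E[\zeta_j\,|\,\K_K]$ have the same covariance at lags above $K+1$. As in \eqref{samelimit}, it follows that $\|X_I^C-\hat X\|_2^2\le C_K/|\ln\epsilon|$. For small $\epsilon$ we have $\K_{\ell/\epsilon}\subset\K_K$, so Lemma~\ref{sums} gives
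\[
\|\E_\epsilon[X_I^S\otimes\hat X]\|_1\le\|\E[X_I^S\,|\,\F_0\vee\K_K]\|_2\,\|\hat X\|_2\lesssim K^{-\varrho}.
\]
Let $\epsilon\to0$ and then $K\to\infty$.
\end{proof}

\section{Homogenisation of the coupled system}\label{sec:hom}

By self-similarity we may drive \eqref{system} by $B^\epsilon_t=\epsilon^HB_{t/\epsilon}$, with $B$ as in \S\ref{sec:pulses}. Then $(\sx_t,\sy_t)=(x^\epsilon_{\epsilon t},y^\epsilon_{\epsilon t})$ solves
\begin{equation}\label{micro}
\dot\sx=\delta f^\epsilon(\sx,\sy),\qquad d\sy=b(\sx,\sy)\,dt+\sigma\,dB,\qquad f^\epsilon=\sum_kc_k^\epsilon f_k .
\end{equation}
Let $\sw_j$ be the corresponding state. The pair $(\sx_j,\sw_j)$ is $\F_j$-measurable. By \eqref{apriori}, the moments of $\sup_{[j,j+1]}|\sw|$ are bounded uniformly in $j$ and $\epsilon$.

\subsection{The conditional Poisson equation}

Let $y_t$, $t\in[0,1]$, be the frozen solution with parameter $x$ and initial state $w$. Define $x^{(1)},y^{(1)},x^{(2)}$, all starting from $0$, by
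\begin{equation}\label{jets}
\dot x^{(1)}=f^\epsilon,\qquad \dot y^{(1)}=D_yb\,y^{(1)}+D_xb\,x^{(1)},\qquad \dot x^{(2)}=D_xf^\epsilon\,x^{(1)}+D_yf^\epsilon\,y^{(1)},
\end{equation}
with coefficients evaluated at $(x,y_t)$. Now start \eqref{micro} from $(x,w)$. By \eqref{apriori}, $\sx_t-x$ is of order $\delta$. By Gronwall's inequality, so is $\sy_t-y_t$. Taylor's formula, used in turn in the equations for $\sx$, $\sy$ and again $\sx$, gives
\begin{equation}\label{taylor}
|\sy_1-y_1-\delta y_1^{(1)}|\le\delta^2P,\qquad|\sx_1-x-\delta x_1^{(1)}-\delta^2x_1^{(2)}|\le\delta^3P .
\end{equation}
Here $P$ is a polynomial in $|w|+|\eta_0|+|\xi_0|$. The component $U$ is the same for both evolutions.

Let $F^\epsilon$ be attached to $f^\epsilon$. For $l\ge j$, write $T_{j,l}(x,w)=T_{l-j}g_{f^\epsilon}(x,\eta_j,\dots,\eta_l,w)$. By Corollary~\ref{equilibria}, the corrector
\[
u_j(x,w)=\sum_{l\ge j}\big(T_{j,l}(x,w)-F^\epsilon_l(x)\big)
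\]
is tame, and $\int u_j(x,w)\mu_j^x(dw)=0$. Define tame functions of $(x,w,\xi_0)$ by
\begin{align*}
\sm&=x_1^{(1)}+u_1(x,w_1)-u_0(x,w)-F^\epsilon_0(x),\\
\sa&=x_1^{(2)}+D_xu_1(x,w_1)\,x_1^{(1)}+D_yu_1(x,w_1)\,y_1^{(1)}-DF_0^\epsilon(x)\,u_0(x,w),
\end{align*}
where $w_1$ is the frozen state at time $1$. By the Markov property, $\bE\sm=0$. These functions have compact support in $x$. They depend on $\epsilon$ only through the convergent coefficients $c_k^\epsilon$, linearly for $\sm$ and quadratically for $\sa$.

\begin{lemma}\label{recursion}
Let $z_j=\sx_j+\delta u_j(\sx_j,\sw_j)$. Then $z_j=\sx_j+O(\delta)$ and
\[
z_{j+1}-z_j=v_j(z_j),\qquad v_j=v_j^Z+v_j^W+v_j^M+v_j^D,
\]
where $v^M_j$ and $v^D_j$ are the constant vector fields
\[
v_j^M=\delta\,\sm_j(\sx_j,\sw_j,\xi_j),\qquad v_j^D=\epsilon\,\sa_j(\sx_j,\sw_j,\xi_j)+O(\delta^3).
\]
The $v_j^M$ are martingale differences for the filtration $(\G_j)$.
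\end{lemma}
\begin{proof}
Insert \eqref{taylor} into $\sx_{j+1}+\delta u_{j+1}(\sx_{j+1},\sw_{j+1})$ and expand to second order in $\delta$. The first order term of $z_{j+1}-z_j$ is $\delta F_j^\epsilon(\sx_j)+\delta\sm_j$. The second order term is $\epsilon$ times the first three terms of $\sa_j$. Finally,
\[
\delta F^\epsilon_j(\sx_j)=\delta F^\epsilon_j(z_j)-\epsilon\,DF^\epsilon_j(\sx_j)\,u_j(\sx_j,\sw_j)+O(\delta^3),
\]
and $\delta F^\epsilon_j=v_j^Z+v_j^W$ by \eqref{decomp}. The last assertion holds because $\bE\sm=0$ and $\xi_j$ is independent of $\G_j$.
\end{proof}

The feedback is now confined to $v^M$ and $v^D$. The fields $v^Z$ and $v^W$ are $\cH$-measurable.

\subsection{Relative compactness}

Fix $\gamma\in(\frac13,\frac12)$ with $\gamma+\gamma_0>1$, and put $\gamma_1=\min(3\gamma,\gamma+\gamma_0)>1$.

\begin{proposition}\label{expansion}
For $s,t\le T$ we have $\|x^\epsilon_{s,t}\|_p\lesssim|t-s|^\gamma$. If $I=[j_0,j_1)$ and $\tau=\epsilon|I|\le T+1$, then
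\begin{equation}\label{davie}
\sx_{j_1}-\sx_{j_0}=(X_I^Z+X_I^W+X_I^M+X_I^D)(\sx_{j_0})+\sum_{\pp,\qq\in\{W,M\}}\partial\XX_I^{\pp\qq}(\sx_{j_0})+O(\tau^{\gamma_1}+\delta).
\end{equation}
\end{proposition}
\begin{proof}
By \eqref{tools} and Proposition~\ref{liftmoments}, $X_I^W$ and $X_I^M$ are $O(\tau^{1/2})$. Also $X_I^Z=O(\tau^{\gamma_0})$ and $X_I^D=O(\tau)$. If $\pp$ or $\qq$ is $Z$ or $D$, the triangle inequality in \eqref{dyadic} gives
\[
\|\XX_I^{\pp\qq}\|_p\lesssim\sum_{2^k<|I|}\frac{|I|}{2^k}(\epsilon2^k)^{1/2+\gamma_0}\lesssim\tau^{1/2+\gamma_0}.
\]
The sums $\XX^{WM}_I$ and $\XX_I^{MM}$ are martingale transforms for $(\G_j)$, so they are $O(\tau)$. The same bound holds for $\XX^{MW}_I$ by \eqref{parts}, and for $\XX_I^{WW}$ by Proposition~\ref{liftmoments}.

Lemma~\ref{rough} therefore applies to $z$. Replacing $z$ by $\sx$, and absorbing the iterated sums which involve $Z$ or $D$, gives \eqref{davie}. Since $\delta\le\tau^{1/2}$, this proves the H\"older bound for $s,t\in\epsilon\mathbb Z$. For $|t-s|\le\epsilon$, equation \eqref{system} gives $\|x^\epsilon_{s,t}\|_p\lesssim|t-s|/\delta\le|t-s|^{1/2}$. The general case follows from these two.
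\end{proof}

We may take $\gamma$ arbitrarily close to $\frac12$. By Kolmogorov's criterion, $x^\epsilon$ is tight in every H\"older space of order less than $\frac12$.

\subsection{The effective coefficients}

For a tame function $g$, let $\langle g\rangle(x)=\E\hat g(x)$ be its mean in the stationary frozen state.

\begin{lemma}\label{averaging}
Let $g$ be tame, with compact support in $x$. Let $I=[j_0,j_1)$ with $\epsilon|I|\to\tau\in(0,T]$. Then
\[
\limsup_{\epsilon\to0}\Big\|\E\Big[\epsilon\sum_{j\in I}g_j(\sx_j,\sw_j,\xi_j)\,\Big|\,\G_{j_0}\Big]-\tau\langle g\rangle(\sx_{j_0})\Big\|_1\lesssim\tau^{1+\gamma}.
\]
\end{lemma}
\begin{proof}
Fix $K$ and let $j\ge j_0+K$. Run the frozen chain from $\sw_{j-K}$, with parameter $\sx_{j-K}$ and the same noise. By Gronwall's inequality, its state at time $j$ is within $C_K\delta$ of $\sw_j$ in $L^p$. Also $\|\sx_j-\sx_{j-K}\|_p\lesssim K\delta$. Corollary~\ref{equilibria}(2) then gives
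\[
\E[g_j(\sx_j,\sw_j,\xi_j)\,|\,\G_{j-K}]=\hat g_j(\sx_{j-K})+O(e^{-cK})+O(C_K\delta).
\]
By Proposition~\ref{expansion}, $\hat g_j(\sx_{j-K})=\hat g_j(\sx_{j_0})+O(\tau^\gamma)$. The mean ergodic theorem in a Sobolev space gives $\sup_x|\epsilon\sum_{j\in I}\hat g_j(x)-\tau\langle g\rangle(x)|\to0$ in $L^1$. Let $\epsilon\to0$ and then $K\to\infty$.
\end{proof}

In the rest of the paper, the means $\langle\sa\rangle$ and $\langle\sm\otimes\sm\rangle$ are computed with the limit $f$ in place of $f^\epsilon$.

\begin{lemma}\label{greenkubo}
The limit $A_\circ$ in \eqref{GK} exists in every $\C^k_b$, and
\begin{align}
\partial A_\circ&=\langle\sa\rangle+\partial\Gamma,\label{gk1}\\
(A_\circ+A_\circ^\top)(x,x)&=\langle\sm\otimes\sm\rangle(x)+\big(\E[F_0\otimes F_0]+\Gamma+\Gamma^\top\big)(x,x).\label{gk2}
\end{align}
\end{lemma}
\begin{proof}
Throughout this proof $f$ replaces $f^\epsilon$, and $y=y^x$ is stationary. Let $w^{s,x'}$ be the state obtained by switching the parameter from $x$ to $x'$ at time $s\in[0,1]$, and let $y^{s,x'}$ be its $y$-component. Put $A_n=\int_0^n(1-\frac tn)R\,dt$, which equals $\frac1n\iint_{0<s<t<n}R(t-s)\,ds\,dt$. By stationarity and the conditional Markov property, $A_n=R_0+\sum_{1\le l<n}(1-\frac ln)R_l$, where
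\begin{align*}
R_0&=\E\iint_{0<s<t<1}f(x,y_s)\otimes f(x',y_t^{s,x'})\,ds\,dt,\\
R_l&=\E\int_0^1f(x,y_s)\otimes T_{1,l}(x',w_1^{s,x'})\,ds .
\end{align*}
We have $\E[\int_0^1f(x,y_s)ds\,|\,\cH]=F_0(x)$. By Corollary~\ref{equilibria}, $R_0$ is smooth and $R_l-\E[F_0\otimes F_l]$ is $O(e^{-cl})$ in every $\C_b^k$. Hence $A_n-\Gamma_n$ converges in every $\C_b^k$. So does $\Gamma_n$, by Proposition~\ref{liftlimits}, because $s_0$ is arbitrary. Thus $A_\circ$ exists.

For \eqref{gk1}, note that $x^{(1)}$ is the superposition of the steps $f(x,y_s)\one_{[s,\infty)}\,ds$. Since the equation for $y^{(1)}$ is linear,
\[
y_t^{(1)}=\int_0^tD_{x'}y_t^{s,x'}\big|_{x'=x}\,f(x,y_s)\,ds .
\]
The chain rule now gives $\partial R_0=\E x_1^{(2)}$ and, for $l\ge1$,
\[
\partial R_l=\E\big[D_xT_{1,l}(x,w_1)\,x_1^{(1)}+D_yT_{1,l}(x,w_1)\,y_1^{(1)}\big],\qquad \partial\,\E[F_0\otimes F_l]=\E\big[DF_l\,x_1^{(1)}\big].
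\]
Subtracting and summing over $l$, we find
\[
\partial A_\circ-\partial\Gamma=\E\big[x_1^{(2)}+D_xu_1\,x_1^{(1)}+D_yu_1\,y_1^{(1)}\big].
\]
This equals $\langle\sa\rangle$, because $u_0$ has mean zero under $\mu_0^x$.

For \eqref{gk2}, the definition of $\sm$ gives
\[
\int_0^nf(x,y_t)\,dt=\sum_{j<n}F_j(x)+\sum_{j<n}\sm_j(x,w_j,\xi_j)+u_0(x,w_0)-u_n(x,w_n).
\]
The two sums are uncorrelated, and the last two terms are bounded in $L^2$. Take covariances, divide by $n$, and let $n\to\infty$.
\end{proof}

\subsection{Proof of Theorem~\ref{thmA}}

\textbf{A. One increment.} Fix $0\le s<t\le T$. Put $\tau=t-s$, $j_0=\lceil s/\epsilon\rceil$ and $I=[j_0,\lceil t/\epsilon\rceil)$. Let $Z^{m,\epsilon}$ be the Hermite process \eqref{hermite} of $B^\epsilon$, and set
\[
Y^\epsilon=x^\epsilon_{s,t}-\sum_{m<m_*}V_m(x^\epsilon_s)\,Z^{m,\epsilon}_{s,t}.
\]
By \eqref{hermite} and \eqref{samelimit}, $X_I^Z-\sum_mV_mZ^{m,\epsilon}_{s,t}\to0$ in $L^2$. So \eqref{davie} gives, up to errors $O(\tau^{\gamma_1})+o(1)$ in $L^1$,
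\begin{align*}
Y^\epsilon&=(X_I^W+X_I^M+X_I^D)(\sx_{j_0})+\sum_{\pp,\qq\in\{W,M\}}\partial\XX_I^{\pp\qq}(\sx_{j_0}),\\
Y^\epsilon\otimes Y^\epsilon&=\big((X_I^W+X_I^M)(\sx_{j_0})\big)^{\otimes2}.
\end{align*}

Given $\G_{j_0}$, the variables $X_I^M$, $X_I^W\otimes X_I^M$, $\XX_I^{WM}$, $\XX_I^{MW}$ and $\XX_I^{MM}$ have mean zero, because $v^W$ is $\cH$-measurable. The conditional mean of $X_I^M\otimes X_I^M$ is that of $\epsilon\sum_{j\in I}\sm_j\otimes\sm_j$. We apply Lemma~\ref{averaging} to $\sa$ and to $\sm\otimes\sm$. To the terms involving only $W$ we apply Proposition~\ref{liftlimits} and \eqref{parts}, noting that $\sx_{j_0}$ is $\F_{j_0}$-measurable. With Lemma~\ref{greenkubo}, we obtain for every $\ell>0$
\begin{equation}\label{key}
\limsup_{\epsilon\to0}\Big(\big\|\E_\epsilon Y^\epsilon-\tau a(x^\epsilon_s)\big\|_1+\big\|\E_\epsilon[Y^\epsilon\otimes Y^\epsilon]-\tau\Sigma(x_s^\epsilon)\big\|_1\Big)\le C\tau^{\gamma_1}.
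\end{equation}
The constant $C$ comes only from \eqref{davie}, the moment bounds and Lemma~\ref{averaging}. It is therefore independent of $\ell$.

\medskip
\textbf{B. The martingale problem.} Let $(x,B,Z)$ be a weak limit point of $(x^\epsilon,B^\epsilon,(Z^{m,\epsilon})_m)$. The joint law of the last two entries does not depend on $\epsilon$, so $Z^m$ is the Hermite process of $B$. Put $\mathcal B_s=\sigma(B)\vee\sigma(x_u:u\le s)$.

Let $\psi$, with $|\psi|\le1$, be a Lipschitz function of finitely many values of $x^\epsilon$ on $[0,s]$ and of $B^\epsilon$ on $[0,T]$. By \eqref{long}, it is within $C_\psi\ell^c$ in $L^2$ of an $\F_{j_0}\vee\K_{\ell/\epsilon}$-measurable variable bounded by $1$. We test \eqref{key} against this variable, and let $\epsilon\to0$ and then $\ell\to0$. Passing to the limit is justified because all moments are bounded. For $Y=x_{s,t}-\sum_mV_m(x_s)Z^m_{s,t}$ we get
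\[
\big\|\E[Y\,|\,\mathcal B_s]-\tau a(x_s)\big\|_1+\big\|\E[Y\otimes Y\,|\,\mathcal B_s]-\tau\Sigma(x_s)\big\|_1\lesssim\tau^{\gamma_1}.
\]

Define
\[
M_t=x_t-x_0-\sum_{m<m_*}\int_0^tV_m(x_u)\,dZ_u^m-\int_0^ta(x_u)\,du .
\]
By Young's estimate in $L^p$, $M_{s,t}=Y-\tau a(x_s)+O(\tau^{\gamma+\gamma_0})$. Consequently $\E[M_{s,t}\,|\,\mathcal B_s]$ and $\E[M_{s,t}^{\otimes2}-\int_s^t\Sigma(x_u)du\,|\,\mathcal B_s]$ are $O(\tau^{\gamma_1})$ in $L^1$. Since $\gamma_1>1$, summing over fine partitions shows that $M$ is a continuous $(\mathcal B_t)$-martingale with bracket $\int_0^t\Sigma(x_u)du$.

On an extension of the probability space, $M=\int\sqrt\Sigma(x)\,d\hat W$ for a Wiener process $\hat W$ in the extended filtration \cite[Theorem 3.4.2]{KS}. This Wiener process is independent of $\mathcal B_0$, and hence of $B$. Thus $x$ solves \eqref{limit}. By \S\ref{sec:interpret}, the law of $(x,B)$ is uniquely determined, so the whole family converges.

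\medskip
\textbf{C. Localisation.} We now drop Convention~\ref{conv}. Multiplying the $f_k$ by a cut-off $\chi(x)$ multiplies $V_m$ by $\chi(x)$, and $A$ by $\chi(x)\chi(x')$. Our estimates are uniform over sums of two translates of a fixed bump function. Therefore $A$ exists on all of $\R^d\times\R^d$ and belongs to $\C_b^\infty$. In particular \eqref{limit} has a unique global solution.

If $\chi=1$ near the ball of radius $n$, the cut-off changes neither $x^\epsilon$ nor $x$ before they leave this ball. The probability that $x$ leaves it before time $T$ tends to $0$ as $n\to\infty$. Weak convergence follows in general.

Finally, suppose that all $m_k<m_*$. Then $A=0$ and $x$ is a measurable function of $B$. In this case, joint weak convergence with $B$ implies convergence in probability. \qed

\section{Appendix}

\subsection{A discrete rough path estimate}

The following lemma combines Kolmogorov's criterion for rough paths \cite[Theorem 3.1]{FH} with an estimate of Davie \cite{Dav}. We include the proof in the form that we use.

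\begin{lemma}\label{rough}
Let $v_j$, $0\le j\le(T+1)/\epsilon$, be random elements of $\sH$, with sums $X_I$ and iterated sums $\XX_I$. Suppose that $\|X_I\|_p\lesssim(\epsilon|I|)^{1/2}$ and $\|\XX_I\|_p\lesssim\epsilon|I|$ for all $I$ and $p$. Let $z_{j+1}=z_j+v_j(z_j)$ and $\gamma\in(\frac13,\frac12)$. Then, for $I=[i,k)$,
\[
\mathcal R_I:=z_k-z_i-X_I(z_i)-\partial\XX_I(z_i)\qquad\text{satisfies}\qquad\|\mathcal R_I\|_p\lesssim(\epsilon|I|)^{3\gamma}.
\]
\end{lemma}
\begin{proof}
Let $\Lambda$ be the maximum of $(|X_J|+|\XX_J|^{1/2})/(\epsilon|J|)^\gamma$ over all dyadic intervals $J$. If $p(\frac12-\gamma)>1$, then
\[
\E\Lambda^p\lesssim\sum_{k:\,\epsilon2^k\le T+2}(\epsilon2^k)^{p(1/2-\gamma)-1}\lesssim1 .
\]
Every interval is a disjoint union of dyadic intervals, with at most two of each length. For adjacent intervals, $\XX_{J\cup J'}=\XX_J+\XX_{J'}+X_J\otimes X_{J'}$. It follows that $|X_I|\le\omega(|I|)$ and $|\XX_I|\le\omega(|I|)^2$ for all $I$, where $\omega(n)=C\Lambda(\epsilon n)^\gamma$. We prove that $|\mathcal R_I|\lesssim\omega(|I|)^3$ pathwise.

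Suppose first that $\omega:=\omega(|I|)\le\omega_0:=1/K$, where $K\ge1$ is chosen below. We show by induction on $|I|$ that $|\mathcal R_I|\le K\omega^3$. If $|I|=1$, then $\mathcal R_I=0$. Otherwise split $I$ into $J=[i,j)$ and $J'=[j,k)$, each of length at most $\frac23|I|$. Then
\[
\mathcal R_I-\mathcal R_J-\mathcal R_{J'}=X_{J'}(z_j)-X_{J'}(z_i)-DX_{J'}(z_i)X_J(z_i)+\partial\XX_{J'}(z_j)-\partial\XX_{J'}(z_i).
\]
The induction hypothesis and $K\omega\le1$ give $|z_j-z_i-X_J(z_i)|\le C\omega^2$ and $|z_j-z_i|\le C\omega$. The right side of the last display is therefore at most $C_1\omega^3$, with $C_1$ independent of $K$. Thus $|\mathcal R_I|\le((\frac23)^{3\gamma-1}K+C_1)\omega^3$, which is at most $K\omega^3$ for large $K$.

Suppose next that $\omega>\omega_0$. If $\omega(1)\le\omega_0$, we cut $I$ into $O(\omega^{1/\gamma})$ pieces to which the first case applies. If $\omega(1)>\omega_0$, then $|z_k-z_i|\lesssim|I|\,\omega(1)\lesssim|I|\,\omega(1)^{1/\gamma}$. In both cases $|z_k-z_i|\lesssim\omega^{1/\gamma}\lesssim\omega^3$. The other two terms of $\mathcal R_I$ are also $O(\omega^3)$.
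\end{proof}

\subsection{Well-posedness of the effective equation}\label{sec:interpret}

Equation \eqref{limit} is a mixed Young--It\^o equation of the type studied in \cite{GN}. Its solutions are understood to be adapted, and H\"older continuous of every order less than $\frac12$. The coefficients $V_m$, $a$ and $\Sigma$ are in $\C_b^\infty$. Since $\Sigma$ is non-negative definite and in $\C^2_b$, its square root is Lipschitz \cite[Theorem 5.2.3]{SV}.

Condition on $B$. The paths $Z^m$ are then deterministic, and H\"older continuous of some order above $\frac12$. The Young equation $d\phi=\sum_mV_m(\phi)dZ^m$ generates a flow of diffeomorphisms $\phi_t$. On $[0,T]$, the spatial derivatives of $\phi_t$ and of its inverse $\psi_t$ are bounded \cite[Chapter 11]{FV}. The inverse satisfies $d\psi_t=-\sum_mD\psi_t\,V_m\,dZ^m_t$.

Let $x$ solve \eqref{limit}, and expand $\psi_t(x_t)$ by Taylor's formula along a partition. The first order terms in $Z$ cancel. A product of an increment of $Z$ with an increment of $x$ or $Z$ has H\"older order above one, so the sum of these products vanishes in the limit. Hence $\tilde x_t=\psi_t(x_t)$ solves
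\[
d\tilde x_t=\Big(D\psi_t\,a+\tfrac12\sum_{i,j}\Sigma^{ij}\partial_i\partial_j\psi_t\Big)(\phi_t(\tilde x_t))\,dt+\big(D\psi_t\sqrt\Sigma\big)(\phi_t(\tilde x_t))\,d\hat W_t .
\]
Conversely, the same expansion shows that $\phi_t(\tilde x_t)$ solves \eqref{limit}. The displayed equation is an It\^o equation with bounded Lipschitz coefficients, so it has a unique strong solution. Thus $x$ exists and is a fixed measurable function of $(B,\hat W)$.

\bigskip
\noindent\textbf{Open Problem.} Does Theorem~\ref{thmA} hold for an elliptic multiplicative noise $\sigma(x,y)\,dB$, say when $H>\frac12$? The response rank and the formulas \eqref{GK} and \eqref{coeff} still have a meaning in that case. Our proof of Lemma~\ref{coupling}, however, uses that the environment cancels in the difference of two solutions, and this requires the noise to be additive.

\end{document}
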